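\documentclass[final,hidelinks,onefignum,onetabnum,a4paper]{siamart250211}

\usepackage{amsfonts,amssymb}
\usepackage[noend]{algpseudocode}

\newsiamremark{remark}{Remark}
\newsiamthm{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tr}{^{\mathsf{T}}}

\title{On total unimodularity \\ and the two disjoint paths problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\headers{On total unimodularity and the two disjoint paths problem}{}

\begin{document}

\maketitle

\begin{abstract}
  A matrix is \emph{totally unimodular} when each of its minors is
  $0$, $1$ or $-1$. Recognising these matrices generalises the two
  disjoint paths problem. The known polynomial tests rest on Seymour's
  decomposition of regular matroids, and the fastest takes cubic time.

  We characterise total unimodularity by a single congruence modulo
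  $4$, which involves the inverse of a weighted Laplacian. It follows
  from a closed formula for the generating polynomial, modulo $2$, of
  the minors congruent to $2$ modulo $4$. The proof is elementary
  linear algebra, with no appeal to connectivity, planarity or matroid
  structure theory.

  The formula gives a randomised test made of one matrix inversion and
  a few matrix products. For a matrix with $n$ rows and columns it
  runs in time $\Ot(n^\omega)$, where $\omega<2.38$, and it also runs
  in polylogarithmic parallel time. We further obtain a randomised
  polynomial algorithm for finding a smallest submatrix that violates
  total unimodularity, and a randomised parallel algorithm for
  recognising regular matroids.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

\subsection{From two paths to unimodular matrices}
\label{ssec:intro:thm}

Given distinct vertices $s_1,t_1,s_2,t_2$ of a graph, a \emph{linkage}
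consists of an $s_1$-$t_1$ path and an $s_2$-$t_2$ path without common
vertices. By the two paths theorem~\cite{Seymour80paths,Thomassen80},
the only obstruction to a linkage is a planar one, up to small
separators. Humeau and Pous~\cite{HumeauPous} recently revisited this
theorem. They replaced the usual chain of reductions by a direct
induction, from which they extracted a short algorithm.

The two paths theorem answers a special case of a question on
matrices. Take the incidence matrix of a connected graph, remove one
row, and append a column with $1$ at $s_1,t_1$ and $-1$ at $s_2,t_2$.
The graph has no linkage exactly when all maximal minors of this
matrix are $0$ or $\pm1$ (Proposition~\ref{prop:linkage}). After
pivoting, this says that a certain matrix is \emph{totally
  unimodular}: all its minors, of every order, are $0$ or $\pm1$.

Totally unimodular matrices are fundamental in integer
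programming~\cite{Schrijver86}. Seymour's decomposition
theorem~\cite{Seymour80regular} builds all of them from network
matrices, their transposes, and two exceptional matrices. It is a much
deeper result than the two paths theorem, and the algorithms based on
it are correspondingly more involved. We show that the general
question also has a short direct answer, of an algebraic nature.

Let $A=(a_{ie})$ be an integer matrix with $r$ rows and with columns
indexed by a set $E$. Take one variable $x_e$ per column, let $X$ be
the diagonal matrix of these variables, and set
\begin{equation}
  \label{eq:laplacian}
  \Delta=AXA\tr,\qquad D=\det\Delta,\qquad
  \Gamma=\Delta^{-1},\qquad Y=A\tr\Gamma A.
\end{equation}
We always assume that $A$ has an odd maximal minor, so that $D$ is
non-zero modulo~$2$. For an incidence matrix, $\Delta$ is the weighted
Laplacian of the graph. Define
\begin{equation}
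  \label{eq:phi}
  \Phi \;=\; r\;-\sum_{e,f\in E}x_e^2\,x_f\,Y_{ef}^3
  \;-\sum_{i=1}^r\sum_{f\in E}\Gamma_{ii}\,a_{if}\,x_f\,(1-x_fY_{ff}).
\end{equation}
Then $D^3\Phi$ is a polynomial with integer coefficients. The
congruences below can be read coefficientwise, after multiplication by
$D^3$.

\begin{theorem}[Unimodularity theorem]
  \label{theo:main}
  Let $T$ be a matrix with entries in $\{0,1,-1\}$ and let
  $A=(I\mid T)$. The following are equivalent:
  \begin{enumerate}
  \item $T$ is totally unimodular,
  \item $\Phi\equiv 0\pmod 4$.
  \end{enumerate}
\end{theorem}

We derive this from a statement on arbitrary integer matrices. Call a
set $B$ of $r$ columns \emph{singly even} when
$\det A_B\equiv2\pmod4$, and let
\[
  W=\sum_{B\text{ singly even}}\ \prod_{e\in B}x_e .
\]

\begin{theorem}[Generalised unimodularity theorem]
  \label{theo:gen}
  For every integer matrix $A$ with an odd maximal minor,
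  \[
    \Phi\equiv \frac{2W}{D}\pmod 4 .
  \]
\end{theorem}

For example, set all variables to $1$. With
$T=\left(\begin{smallmatrix}1&1\\1&1\end{smallmatrix}\right)$ we find
$\Phi=2-\frac{78}{125}-\frac{48}{25}=-\frac{68}{125}$, which is $0$
modulo $4$. With
$T=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ we find
$\Phi=2-\frac{22}{27}-\frac23=\frac{14}{27}$, which differs from
$2W/D=\frac29$ by $\frac8{27}$.

The proof has two steps. Any $r-1$ independent columns span a
hyperplane modulo $2$, and this hyperplane has a unique normal vector.
We first compute the weighted sum, over all such sets of columns, of
any cubic form in the normal vector. Quadratic forms are handled by
the Cauchy--Binet formula. Cubic ones need an extra argument, specific
to characteristic two. We then observe that being singly even is
detected by cubic forms: a linear factor says that the determinant is
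even, and a quadratic factor reads off its second binary digit.

\subsection{Total unimodularity problem}
\label{ssec:intro:algo}

Call \emph{violator} a square submatrix whose determinant is not $0$
or $\pm1$. We consider the following problem and its decision version.

\medskip
\noindent\textsc{Total Unimodularity or Smallest Violator}\\
\noindent\textbf{Input:} A matrix $T$ with entries in $\{0,1,-1\}$,
with $n$ rows and columns in total.\\
\noindent\textbf{Output:} A violator of minimum order, or the answer that
there is none.
\medskip

Seymour's theorem puts the decision version in polynomial time
(see~\cite[Chapter~20]{Schrijver86}). The best bound we know of is
Truemper's $O(n^3)$~\cite{Truemper90}; the implementation by Walter
and Truemper~\cite{WalterTruemper} follows a simplified $O(n^5)$
version. These algorithms search for separations, recurse on the
pieces, and recognise network matrices. Repeated calls produce a
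violator that is minimal for inclusion, but not necessarily of minimum
order.

Our test evaluates~\eqref{eq:phi} at a random point. Below,
$\omega>2$ is any constant such that $n\times n$ integer matrices with
bounded entries can be multiplied in time $\Ot(n^\omega)$, and $\Ot$
hides logarithmic factors. One can take $\omega<2.38$~\cite{CW90}.

\begin{theorem}
  \label{theo:algo}
  There are randomised algorithms, with error probability at most
  $1/4$, for the following tasks.
  \begin{enumerate}
  \item Decide whether $T$ is totally unimodular, in time
    $\Ot(n^\omega)$, or in polylogarithmic time on polynomially many
    processors. A totally unimodular matrix is never rejected.
  \item Find a violator of minimum order, if there is one, in time
    $\Ot(n^{\omega+2})$.
  \item Given a $0/1$ matrix, change the signs of some entries so that
    it becomes totally unimodular, or report that this is impossible,
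    in polylogarithmic time on polynomially many processors.
  \end{enumerate}
\end{theorem}

The third task amounts to recognising the regular matroids among the
binary ones. To our knowledge, the first item is the first subcubic
test, the first test in randomised \textsc{NC}, and the first
polynomial test that does not rely on the decomposition theorem. We
know of no earlier polynomial algorithm for the second task.

Several ideas come from earlier work. Evaluating a determinant at a
random point to detect a combinatorial structure goes back to
Lov\'asz~\cite{Lovasz79}. Bj\"orklund and Husfeldt~\cite{BH19} found
shortest linkages by computing modulo $4$, using permanents in the
manner of Valiant~\cite{Valiant79}. The rings we compute in were used
for shortest even cycles by Bj\"orklund, Husfeldt and
Kaski~\cite{BHK22}; see~\cite{CCLMW26,PantSingh26} for recent work in
that direction. Lemma~\ref{lem:transfer} is a form of the transfer
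current theorem~\cite{BurtonPemantle,Lyons03}. The sum over pairs in
Claim~\ref{claim:pairs} was suggested by the crossing parities of the
Hanani--Tutte theorem~\cite{Tutte70}. The vanishing of a product of
three linear forms on all normal vectors is the dual form of the
three-elements problem, studied structurally by
Seymour~\cite{Seymour86} and by Geelen, Gerards and
Whittle~\cite{GGW26}.

Our method has limits. It is randomised, and we do not know how to
choose the evaluation point deterministically. A positive answer comes
without a decomposition. For the two disjoint paths problem itself it
is slower than the dedicated algorithms, such as~\cite{Tholey06}.

\subsection{Contributions}
\label{ssec:intro:contrib}

We provide:
\begin{itemize}
\item a formula for the third moments of the normal vectors of a
  binary matrix (Section~\ref{sec:normals});
\item a characterisation of total unimodularity by one congruence
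  (Section~\ref{sec:theorem});
\item a five-line $\Ot(n^\omega)$ test, and algorithms for smallest
  violators and for signings (Section~\ref{sec:algorithm}).
\end{itemize}

\subsection{Outline}
\label{ssec:intro:outline}

Section~\ref{sec:defs} contains the definitions, together with two
classical facts that relate violators and linkages to singly even
sets.

Section~\ref{sec:normals} takes place modulo $2$. Its main result is
Proposition~\ref{prop:cubic}, which already gives a formula for the
two disjoint paths problem (Corollary~\ref{cor:twopaths}).

In Section~\ref{sec:theorem} we express $W$ through normal vectors and
prove Theorems~\ref{theo:gen} and~\ref{theo:main}.
Section~\ref{sec:algorithm} is devoted to Theorem~\ref{theo:algo}.

\section{Definitions}
\label{sec:defs}

\subsection{Standard notations and terminology}
\label{ssec:notation}

Throughout, $A$ is an integer matrix with $r\ge1$ rows and with
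columns $a_e$, indexed by a linearly ordered set $E$. For
$S\subseteq E$, the submatrix formed by the columns in $S$ is $A_S$,
and $x^S=\prod_{e\in S}x_e$. We abbreviate $S\cup\{e\}$ and
$S\setminus\{e\}$ to $S+e$ and $S-e$. The standard bilinear form is
$\ip{u}{v}=u\tr v$. A set $B$ of $r$ columns is an \emph{odd basis}
when $\det A_B$ is odd.

We use two determinant identities, valid over any commutative ring.
The \emph{Cauchy--Binet formula} states that, for two $r\times E$
matrices $A'$ and $A$,
\begin{equation}
  \label{eq:cb}
  \det(A'XA\tr)=\sum_{|B|=r}x^B\det A'_B\,\det A_B .
\end{equation}
If $M$ is invertible and $U,V$ are matrices with $k$ columns, then
\begin{equation}
  \label{eq:update}
  \det(M+UV\tr)=\det M\cdot\det(I_k+V\tr M^{-1}U).
\end{equation}

Let $\mathcal O$ be the ring of fractions $P/Q$ with $P,Q\in\Z[x]$ and
$Q\notin2\Z[x]$. Its quotient by $2$ is the field $K=\F_2(x)$ of
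rational functions. Congruences modulo $2$ or $4$ are taken in
$\mathcal O$. Since $\F_2[x]$ is a domain, a polynomial of $\Z[x]$ is
divisible by $4$ in $\mathcal O$ exactly when all its coefficients are
divisible by $4$.

\subsection{Laplacians}
\label{ssec:laplacians}

Assume that $A$ has an odd basis. By~\eqref{eq:cb},
\[
  D=\sum_{|B|=r}(\det A_B)^2x^B\equiv\sum_{B\text{ odd basis}}x^B\pmod2 .
\]
Hence $D$ is invertible in $\mathcal O$, and the symmetric matrices
$\Gamma$ and $Y$ of~\eqref{eq:laplacian} have entries in $\mathcal O$.
We set
\[
  g_e=\Gamma a_e\qquad\text{and}\qquad\pi_e=x_eY_{ee},
\]
so that $Y_{ef}=\ip{a_e}{g_f}$. The derivative with respect to $x_f$
is written $\partial_f$.

\begin{proposition}
  \label{prop:basic}
  The following hold in $\mathcal O$:
  \begin{enumerate}
  \item $\sum_f x_f\ip{g_f}{a}\,a_f=a$ for every vector $a$; in
    particular $\sum_f x_fY_{ef}\,a_f=a_e$,
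  \item $\sum_f\pi_f=r$,
  \item $\partial_fD=DY_{ff}$ and $\partial_f\Gamma=-g_fg_f\tr$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  We have $\Delta=\sum_fx_fa_fa_f\tr$. The first item reads
  $\Delta\Gamma a=a$, and the second says that $\Delta\Gamma$ has
  trace $r$. The third follows from $\partial_f\Delta=a_fa_f\tr$ and
  the usual rules for differentiating a determinant and an inverse.
\end{proof}

\subsection{Violators}
\label{ssec:violators}

Let $T$ have $r$ rows and let $A=(I\mid T)$. A set $B$ of $r$ columns
of $A$ determines a square submatrix of $T$: its columns are those of
$T$ that lie in $B$, and its rows are those whose unit column is not
in $B$. This is a bijection, provided we allow the empty submatrix,
and it preserves determinants up to sign. The unit columns form an odd
basis.

The next fact is due to Gomory (see~\cite{Camion65}
and~\cite[Theorem~19.3]{Schrijver86}). We recall its proof.

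\begin{proposition}
  \label{prop:gomory}
  In a matrix with entries in $\{0,1,-1\}$, a violator that contains
  no other violator has determinant $\pm2$.
\end{proposition}
\begin{proof}
  Let $M$ be such a violator, of order $k$. Then $k\ge2$, and the
  statement is clear for $k=2$. If $k\ge3$, permute and negate rows so
  that $M_{11}=1$. Clear the rest of the first column by row
  operations, and remove the first row and column. Every minor of the
  resulting matrix $M'$ is a minor of $M$ of order one more. Thus $M'$
  has entries in $\{0,1,-1\}$, has the same determinant as $M$, and
  contains no smaller violator. We conclude by induction on $k$.
\end{proof}

Consequently, $T$ is totally unimodular if and only if $W=0$.
Moreover, every violator of minimum order corresponds to a singly even
set.

\subsection{Linkages}
\label{ssec:linkages}

Let $G$ be a connected graph with distinct vertices $s_1,t_1,s_2,t_2$.
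Fix a vertex $v_0$ and orient the edges arbitrarily. The
\emph{incidence matrix} of $G$ has one row per vertex other than
$v_0$, and the column $1_v-1_w$ for each edge $vw$. Here $1_v$ is a
unit vector, and $1_{v_0}=0$. A \emph{$2$-forest} is a spanning forest
with exactly two trees.

\begin{proposition}
  \label{prop:linkage}
  Let $A$ be the incidence matrix of $G$ with the additional column
  $y=1_{s_1}+1_{t_1}-1_{s_2}-1_{t_2}$. All maximal minors of $A$ are
  in $\{0,\pm1,\pm2\}$, and one of them is $\pm2$ if and only if $G$
  has a linkage.
\end{proposition}
\begin{proof}
  As is well known, a maximal minor avoiding $y$ is $\pm1$ if its
  edges form a spanning tree, and $0$ otherwise. Consider a set $F$ of
  $r-1$ edges. If $F$ contains a cycle, then its columns are
  dependent. Otherwise $F$ is a $2$-forest; let $U$ be the vertex set
  of its tree that avoids $v_0$. The linear forms
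  $b\mapsto\det(A_F\mid b)$ and $b\mapsto\sum_{v\in U}b_v$ both vanish
  on the columns of $F$, and both take the value $\pm1$ on an edge
  leaving $U$. They are therefore equal up to sign, and
  \[
    \det(A_F\mid y)=\pm\big(|U\cap\{s_1,t_1\}|-|U\cap\{s_2,t_2\}|\big).
  \]
  This is $\pm2$ exactly when one tree contains $s_1,t_1$ and the
  other contains $s_2,t_2$. Such a $2$-forest contains a linkage.
  Conversely, a linkage grows into such a $2$-forest, since $G$ is
  connected.
\end{proof}

Multiplying $A$ by the inverse of the submatrix of a spanning tree
brings it to the form $(I\mid T)$ and preserves maximal minors up to
sign. The matrix $T$ is then totally unimodular if and only if $G$ has
no linkage.

\section{Normal vectors}
\label{sec:normals}

In this section, $A$ has an odd basis and everything is reduced modulo
$2$: all equalities hold over the field $K$. The letter $J$ always
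denotes a set of $r-1$ columns.

\begin{definition}
  The \emph{normal vector} of $J$ is the vector $u_J\in\F_2^r$ such
  that $\ip{u_J}{a}=\det(A_J\mid a)$ for all $a$.
\end{definition}

If the columns in $J$ are dependent over $\F_2$, then $u_J=0$.
Otherwise $u_J$ is the unique non-zero vector of $\F_2^r$ orthogonal
to them. Note that $\ip{u_J}{a_e}=1$ if $e\notin J$ and $J+e$ is an
odd basis, and that $\ip{u_J}{a_e}=0$ in all other cases.

\subsection{Second moments}

\begin{proposition}
  \label{prop:quadratic}
  For every $f\in E$,
  \[
    \sum_Jx^Ju_Ju_J\tr=D\,\Gamma
    \qquad\text{and}\qquad
    \sum_{J\not\ni f}x^Ju_Ju_J\tr
    =D\big((1-\pi_f)\Gamma+x_fg_fg_f\tr\big).
  \]
\end{proposition}
\begin{proof}
  Let $a,b$ be vectors and $t$ a new variable. Apply~\eqref{eq:cb} to
  $(A\mid a)$ and $(A\mid b)$, with the variable $t$ on the last
  column. The coefficient of $t$ in $\det(\Delta+tab\tr)$ is then
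  $\sum_Jx^J\ip{u_J}{a}\ip{u_J}{b}$. By~\eqref{eq:update}, it is also
  $D\ip{b}{\Gamma a}$. This proves the first equality.

  The operator $1-x_f\partial_f$ keeps exactly the monomials $x^J$
  with $f\notin J$. Applying it to the first equality gives the
  second, by Proposition~\ref{prop:basic}.
\end{proof}

\subsection{Coordinates in an odd basis}

Fix two vectors $a,b\in\F_2^r$. For an odd basis $B$, let
$\alpha^B,\beta^B\in\F_2^E$ be their coordinate vectors in $B$,
extended by zero outside $B$. Define also $\alpha,\beta\in K^E$ by
\[
  \alpha_e=x_e\ip{g_e}{a}\qquad\text{and}\qquad\beta_e=x_e\ip{g_e}{b}.
\]
We have $A\alpha^B=A\alpha=a$ and $A\beta^B=A\beta=b$, using
Proposition~\ref{prop:basic}. The vectors $\alpha$ and $\beta$ behave
like averages of the $\alpha^B$ and $\beta^B$, even inside
$2\times2$ determinants.

\begin{lemma}
  \label{lem:transfer}
  For distinct $e,f\in E$,
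  \[
    \sum_{B\text{ odd basis}}x^B\big(\alpha^B_e\beta^B_f+\alpha^B_f\beta^B_e\big)
    =D\,(\alpha_e\beta_f+\alpha_f\beta_e).
  \]
\end{lemma}
\begin{proof}
  Let $s,t$ be new variables. Obtain $A'$ from $A$ by adding $sa$ to
  column $e$ and $tb$ to column $f$. We compute the coefficient of
  $st$ in $\det(A'XA\tr)$ in two ways.

  By~\eqref{eq:cb}, this determinant is the sum of
  $x^B\det(A_B^{-1}A'_B)$ over the odd bases $B$. The matrix
  $A_B^{-1}A'_B$ is the identity, with $s\alpha^B$ added to column $e$
  if $e\in B$, and $t\beta^B$ added to column $f$ if $f\in B$. The
  coefficient of $st$ in its determinant is
  $\alpha^B_e\beta^B_f+\alpha^B_f\beta^B_e$. This remains true when
  $e$ or $f$ is outside $B$, as both quantities are then zero.

  On the other hand,
  $A'XA\tr=\Delta+(sa\mid tb)(x_ea_e\mid x_fa_f)\tr$.
  By~\eqref{eq:update}, its determinant is
  \[
    D\det\begin{pmatrix}1+s\alpha_e&t\beta_e\\ s\alpha_f&1+t\beta_f\end{pmatrix},
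  \]
  in which $st$ has coefficient $D(\alpha_e\beta_f+\alpha_f\beta_e)$.
\end{proof}

\subsection{Third moments}

The following proposition is the heart of the paper.

\begin{proposition}
  \label{prop:cubic}
  For all $a,b\in\F_2^r$ and $c\in K^r$,
  \[
    \sum_Jx^J\ip{u_J}{a}\ip{u_J}{b}\ip{u_J}{c}
    =D\sum_{e\in E}x_e^2\,\ip{g_e}{a}\ip{g_e}{b}\ip{g_e}{c}.
  \]
\end{proposition}
\begin{proof}
  Both sides are $K$-linear in $c$. Since $\Delta$ is invertible, the
  vectors $\Delta\varphi$ with $\varphi\in\F_2^r$ span $K^r$. We may
  thus assume that $c=\Delta\varphi$ for such a $\varphi$. Put
  $\varphi_e=\ip{\varphi}{a_e}\in\F_2$. Then
  \[
    c=\sum_ex_e\varphi_ea_e\qquad\text{and}\qquad\ip{g_e}{c}=\varphi_e,
  \]
  so the right-hand side of the statement is
  $D\sum_e\varphi_e\alpha_e\beta_e$.

  In the left-hand side, expand
  $\ip{u_J}{c}=\sum_ex_e\varphi_e\ip{u_J}{a_e}$. The pairs $(J,e)$
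  that contribute are those for which $B=J+e$ is an odd basis. For
  such a pair, Cramer's rule gives $\ip{u_J}{a}=\alpha^B_e$ and
  $\ip{u_J}{b}=\beta^B_e$. It therefore remains to prove that
  \begin{equation}
    \label{eq:diagonal}
    \sum_{B\text{ odd basis}}x^B\sum_e\varphi_e\alpha^B_e\beta^B_e
    =D\sum_e\varphi_e\alpha_e\beta_e .
  \end{equation}
  To this end, we rewrite the inner sums with $2\times2$ determinants.

  \medskip
  \begin{minipage}{.9\linewidth}
    \begin{claim}
      \label{claim:pairs}
      If $\lambda,\mu\in K^E$ satisfy $A\lambda=a$ and $A\mu=b$, then
      \[
        \sum_e\varphi_e\lambda_e\mu_e
        =\ip{\varphi}{a}\ip{\varphi}{b}
        +\sum_{e<f}\varphi_e\varphi_f(\lambda_e\mu_f+\lambda_f\mu_e).
      \]
    \end{claim}
    \emph{Proof.} We have $\ip{\varphi}{a}=\sum_e\varphi_e\lambda_e$
    and $\ip{\varphi}{b}=\sum_f\varphi_f\mu_f$. Expand the product of
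    these two sums, and use $\varphi_e^2=\varphi_e$ in the diagonal
    terms.\hfill$\lhd$
  \end{minipage}
  \medskip

  \noindent
  Apply the claim to each pair $(\alpha^B,\beta^B)$, multiply by
  $x^B$, and sum over the odd bases. The $x^B$ add up to $D$, so
  Lemma~\ref{lem:transfer} shows that the left-hand side
  of~\eqref{eq:diagonal} is
  \[
    D\Big(\ip{\varphi}{a}\ip{\varphi}{b}
    +\sum_{e<f}\varphi_e\varphi_f(\alpha_e\beta_f+\alpha_f\beta_e)\Big).
  \]
  By the claim for $(\alpha,\beta)$, this is the right-hand side
  of~\eqref{eq:diagonal}.
\end{proof}

For graphs, we get a criterion for linkages that only requires solving
three Laplacian systems. It is not needed in the sequel.

\begin{corollary}
  \label{cor:twopaths}
  Let $A$ be the incidence matrix of a connected graph $G$. Over $K$,
  let $\rho=\Gamma(1_{s_1}+1_{s_2})$, $\sigma=\Gamma(1_{s_2}+1_{t_1})$
  and $\tau=\Gamma(1_{t_1}+1_{t_2})$, extended by zero at $v_0$. Then
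  $G$ has a linkage if and only if
  \[
    \sum_{vw\in E(G)}x_{vw}^2\,(\rho_v+\rho_w)(\sigma_v+\sigma_w)(\tau_v+\tau_w)\ne0 .
  \]
\end{corollary}
\begin{proof}
  By the proof of Proposition~\ref{prop:linkage}, $u_J\neq0$ only when
  $J$ is a $2$-forest, and $u_J$ is then the indicator vector of one
  of its trees. By Proposition~\ref{prop:cubic}, $D$ times the above
  sum is the sum of $x^J$ over the $2$-forests that separate $s_1$
  from $s_2$, $s_2$ from $t_1$, and $t_1$ from $t_2$. These are the
  $2$-forests that contain a linkage.
\end{proof}

\section{Unimodularity theorem}
\label{sec:theorem}

\subsection{Halving a determinant}

For $f\in E$ and a symmetric $r\times r$ matrix $S$ over a commutative
ring, let
\[
  q_f[S]=\sum_i\frac{a_{if}(a_{if}-1)}{2}\,S_{ii}
  +\sum_{i<j}a_{if}a_{jf}\,S_{ij}.
\]
This is a linear form in $S$ with integer coefficients, and
\begin{equation}
  \label{eq:twice}
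  2q_f[S]=a_f\tr Sa_f-\sum_ia_{if}S_{ii}.
\end{equation}
For a vector $u$ we write $q_f(u)=q_f[uu\tr]$. If $u$ is an integer
vector with entries in $\{0,1\}$ and $k=\ip{u}{a_f}$,
then~\eqref{eq:twice} gives $q_f(u)=k(k-1)/2$. When $k$ is even, this
has the same parity as $k/2$.

\begin{lemma}
  \label{lem:halving}
  Let $B$ be a set of $r$ columns. In $\F_2$, the sum
  \[
    \sum_{f\in B}\big(1+\ip{u_{B-f}}{a_f}\big)\,q_f(u_{B-f})
  \]
  is $1$ if $B$ is singly even, and $0$ otherwise.
\end{lemma}
\begin{proof}
  For every $f\in B$, the value $\ip{u_{B-f}}{a_f}$ is the parity of
  $\det A_B$. We distinguish three cases, according to the rank of
  $A_B$ over $\F_2$.

  \medskip\noindent\emph{1. The rank is $r$.} Then $\det A_B$ is odd,
  and the first factor of each term vanishes.

  \medskip\noindent\emph{2. The rank is at most $r-2$.} Then all the
  vectors $u_{B-f}$ are zero, and so is the sum. Integer row
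  operations of determinant $\pm1$ make two rows of $A_B$ even, so
  that $4$ divides $\det A_B$.

  \medskip\noindent\emph{3. The rank is $r-1$.} Let $u$ be the unique
  non-zero vector of $\F_2^r$ orthogonal to the columns in $B$. Each
  $u_{B-f}$ is either $u$ or $0$. View $u$ as an integer vector with
  entries in $\{0,1\}$, and pick $i$ with $u_i=1$. Replacing row $i$
  of $A_B$ by $u\tr A_B$ does not change the determinant, and the new
  entries $\ip{u}{a_f}$ are even. Expand the determinant along this
  row. The cofactor of position $(i,f)$ has the parity of the $i$th
  entry of $u_{B-f}$, so it is odd exactly when $u_{B-f}=u$. Hence,
  modulo $2$,
  \[
    \frac{\det A_B}{2}
    \equiv\sum_{f:\;u_{B-f}=u}\frac{\ip{u}{a_f}}{2}
    \equiv\sum_{f:\;u_{B-f}=u}q_f(u)
    \equiv\sum_{f\in B}q_f(u_{B-f}).
  \]
  This is the sum in the statement, whose first factors are all $1$ in
  this case.
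\end{proof}

\subsection{Summing over all minors}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{theo:gen}]
  Multiply the sum in Lemma~\ref{lem:halving} by $x^B$, add over all
  $B$, and write $J=B-f$. Since $q_f[\,\cdot\,]$ is linear, we obtain,
  modulo $2$,
  \[
    W\equiv\sum_{f\in E}x_f\;q_f\Big[\sum_{J\not\ni f}x^Ju_Ju_J\tr
    -\sum_{J\not\ni f}x^J\ip{u_J}{a_f}\,u_Ju_J\tr\Big].
  \]
  The first inner sum is given by Proposition~\ref{prop:quadratic}. In
  the second one, the condition $f\notin J$ can be dropped, because
  $\ip{u_J}{a_f}=0$ when $f\in J$. Proposition~\ref{prop:cubic},
  applied with $c=a_f$ and with unit vectors $a,b$, shows that this
  sum is $D\sum_ex_e^2Y_{ef}\,g_eg_e\tr$.

  Define the following symmetric matrices over $\mathcal O$:
  \[
    S_f=x_f\Big((1-\pi_f)\Gamma+x_fg_fg_f\tr-\sum_ex_e^2Y_{ef}\,g_eg_e\tr\Big).
  \]
  We have just shown that $W/D\equiv\sum_fq_f[S_f]\pmod2$. Multiplying
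  by $2$ and using~\eqref{eq:twice} gives
  \begin{equation}
    \label{eq:lifted}
    \frac{2W}{D}\equiv\sum_fa_f\tr S_fa_f-\sum_i\sum_fa_{if}(S_f)_{ii}\pmod4 .
  \end{equation}

  We compute both sums exactly in $\mathcal O$. As $\sum_f\pi_f=r$,
  the first one is
  \[
    \sum_f\big((1-\pi_f)\pi_f+\pi_f^2\big)-\sum_{e,f}x_e^2x_fY_{ef}^3
    \;=\;r-\sum_{e,f}x_e^2x_fY_{ef}^3 .
  \]
  For the second one, fix $i$. Then $\sum_fa_{if}(S_f)_{ii}$ equals
  \[
    \Gamma_{ii}\sum_fa_{if}x_f(1-\pi_f)
    +\sum_fx_f^2(g_f)_i^2\,a_{if}
    -\sum_ex_e^2(g_e)_i^2\sum_fx_fY_{ef}\,a_{if}.
  \]
  By Proposition~\ref{prop:basic}, $\sum_fx_fY_{ef}\,a_{if}=a_{ie}$,
  so the last two terms cancel. The right-hand side
  of~\eqref{eq:lifted} is therefore $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
  By Theorem~\ref{theo:gen}, $\Phi\equiv0\pmod4$ if and only if
  $W\equiv0\pmod2$. The coefficients of $W$ are $0$ or $1$, so this
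  means $W=0$. By Proposition~\ref{prop:gomory}, this holds exactly
  when $T$ is totally unimodular.
\end{proof}

\section{Total unimodularity problem}
\label{sec:algorithm}

Let $T$ be a non-empty $r\times q$ matrix with entries in
$\{0,1,-1\}$, let $n=r+q$, and let $A=(I\mid T)$. We describe the
three algorithms of Theorem~\ref{theo:algo} and bound their error.
Their running times are analysed in Section~\ref{sec:complexity}.

We rely on the Schwartz--Zippel lemma~\cite{Schwartz80,Zippel79}: over
a finite field $\F$, a non-zero polynomial of degree $k$ vanishes at a
uniformly random point with probability at most $k/|\F|$.

\subsection{Method}

Let $d$ be the least integer of the form $2\cdot3^l$ such that
$2^d\ge16n^2$; thus $d=O(\log n)$. The cyclotomic polynomial
$h=\xi^d+\xi^{d/2}+1$ is irreducible over $\F_2$, because $2$ is a
primitive root modulo $3^{l+1}$. We compute in the ring
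\[
  R=(\Z/4\Z)[\xi]/(h).
\]
Its quotient $\F=R/2R$ is the field with $2^d$ elements. An element of
$R$ is invertible exactly when its image in $\F$ is non-zero, and
multiplication by $2$ induces a bijection from $\F$ to $2R$.

\begin{proposition}
  \label{prop:evaluation}
  Let $z\in\F^E$ satisfy $D(z)\ne0$, and replace the variables $x$ by
  any lift of $z$ to $R^E$. Then $\Delta$ is invertible over $R$, and
  formula~\eqref{eq:phi} evaluates to $2\,W(z)/D(z)$.
\end{proposition}
\begin{proof}
  The determinant of $\Delta$ is invertible in $R$, since it reduces
  to $D(z)$. By Theorem~\ref{theo:gen}, all coefficients of the
  integer polynomial $D^3\Phi-2D^2W$ are divisible by $4$. This
  polynomial therefore vanishes on $R^E$, and it suffices to divide by
  $D^3$.
\end{proof}

We can thus evaluate $W$, modulo $2$, at any point where $D$ is
non-zero. This gives Algorithm~\ref{algo:tu}.

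\begin{algorithm}[t]
  \caption{Testing total unimodularity.}
  \label{algo:tu}
  \begin{algorithmic}[1]
    \Procedure{\bf TU}{$T$}\Comment{the answer False is always correct}
    \State $A\gets(I\mid T)$; draw each $x_e$ uniformly at random in $R$
    \State $\Delta\gets AXA\tr$
    \State \textbf{if} $\Delta$ is singular modulo $2$ \textbf{then return} True
    \State $\Gamma\gets\Delta^{-1}$; \ $Y\gets A\tr\Gamma A$
    \State \textbf{return} $\Big(\sum_{e,f}x_e^2x_fY_{ef}^3
      +\sum_{i,f}\Gamma_{ii}a_{if}x_f(1-x_fY_{ff})=r\text{ in }R\Big)$
    \EndProcedure
  \end{algorithmic}
\end{algorithm}

\begin{proposition}
  \label{prop:correct}
  If $T$ is totally unimodular, then Algorithm~\ref{algo:tu} returns
  True. Otherwise it returns False with probability at least
  $1-1/(8n)$.
\end{proposition}
\begin{proof}
  Let $z\in\F^E$ be the reduction of the random point. By
  Proposition~\ref{prop:evaluation}, the algorithm returns False
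  exactly when $D(z)W(z)\neq0$. If $T$ is totally unimodular, then
  $W=0$. Otherwise $DW$ is a non-zero polynomial of degree $2r$ over
  $\F_2$. It vanishes at $z$ with probability at most
  $2r/2^d\le1/(8n)$.
\end{proof}

\subsection{Extracting a smallest violator}
\label{sec:violator}

We first compute the minimum order $k$ of a violator. Draw $z\in\F^E$
at random. Substitute $z_e$ for $x_e$ when $e$ is a unit column, and
$tz_e$ when $e$ is a column of $T$, where $t$ is a new variable. This
turns $W$ and $D$ into polynomials $W_z,D_z\in\F[t]$ of degree at most
$r$. The exponent of $t$ contributed by a set $B$ is the order of the
corresponding submatrix of $T$.

If there is no violator, then $W_z=0$. Otherwise, by
Proposition~\ref{prop:gomory}, $W_z$ has no term of degree less than
$k$, and its coefficient of $t^k$ is a non-zero polynomial of degree
$r$ in $z$. The constant coefficient of $D_z$ is the product of the
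$z_e$ over the unit columns. With probability at least $1-1/(8n)$,
neither coefficient vanishes.

In that case, among any $2r+1$ distinct elements of $\F$, at least
$r+1$ are not roots of $D_z$. We evaluate $W_z$ at these elements by
Proposition~\ref{prop:evaluation}, interpolate, and read $k$ as the
lowest degree that occurs.

To find the violator itself, consider the rows and columns of $T$ one
at a time. Delete the current one if the remaining matrix still has a
violator of order $k$. At the end, the matrix has a violator of order
$k$, and each of its rows and columns belongs to all such violators.
Hence it is itself that violator. We keep the same field throughout
and compute at most $n+1$ minimum orders. The total error probability
is at most $(n+1)/(8n)\le1/4$.

\subsection{Computing signings}
\label{sec:signing}

Suppose now that $T$ has entries in $\{0,1\}$, and let $P$ be the set
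of positions of its non-zero entries. For $C\in\F_2^P$, let $T_C$ be
obtained from $T$ by negating the entries at the positions where $C$
is $1$. Let $W_C$ be the corresponding polynomial $W$, reduced modulo
$2$. We look for $C$ such that $W_C=0$. Note that $D$, modulo $2$,
does not depend on $C$.

\begin{lemma}
  \label{lem:affine}
  The map $C\mapsto W_C$ is affine over $\F_2$.
\end{lemma}
\begin{proof}
  We have $T_C=T-2C$, where $C$ is viewed as a $0/1$ matrix. By
  multilinearity, each minor of $T_C$ is congruent modulo $4$ to the
  corresponding minor of $T$, plus twice a linear form in $C$. If the
  minor of $T$ is odd, then its monomial appears in no $W_C$. If it is
  even, then the coefficient of its monomial in $W_C$ is the parity of
  half the minor of $T_C$, which is affine in $C$.
\end{proof}

Draw $|P|+2$ independent random points $z\in\F^E$, and discard those
with $D(z)=0$. For each remaining point, compute $W_C(z)$ for $C=0$
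and for every unit vector $C$. By Lemma~\ref{lem:affine}, the
condition $W_C(z)=0$ then becomes a system of $d$ explicit affine
equations over $\F_2$ in the unknown $C$. Gather all these equations,
and return a solution if there is one.

If $T_C$ is totally unimodular, then $C$ is a solution. If it is not,
then each point eliminates $C$ with probability at least $1/2$, by the
proof of Proposition~\ref{prop:correct}. There are $2^{|P|}$ vectors
$C$. Hence, with probability at least $3/4$, the solutions are exactly
the totally unimodular signings.

\subsection{Complexity}
\label{sec:complexity}

\begin{proposition}
  \label{prop:complexity}
  Given a point $z\in\F^E$, one can compute $D(z)$, and also $W(z)$ if
  $D(z)\ne0$, in time $\Ot(n^\omega)$. This can also be done in
  polylogarithmic time on polynomially many processors.
\end{proposition}
\begin{proof}
  Elements of $R$ have $O(\log n)$ bits. A matrix product over $R$ or
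  $\F$ reduces to $d^2$ products of integer matrices with bounded
  entries. Thus $\Delta$ is obtained in time $\Ot(n^\omega)$. Over the
  field $\F$, its determinant and, when it exists, its inverse are
  computed within the same bound~\cite{IMH82}. If $\Gamma_0$ is any
  lift of this inverse to $R$, then
  $\Gamma=\Gamma_0(2I-\Delta\Gamma_0)$. Indeed,
  \[
    I-\Delta\Gamma_0(2I-\Delta\Gamma_0)=(I-\Delta\Gamma_0)^2,
  \]
  which is zero since all entries of $I-\Delta\Gamma_0$ lie in $2R$.
  Two more products give $Y$, and evaluating~\eqref{eq:phi} takes
  $O(n^2)$ ring operations. We conclude by
  Proposition~\ref{prop:evaluation}.

  In parallel, the determinant and the adjugate of $\Delta$ are
  computed by Berkowitz's algorithm~\cite{Berkowitz84}, which works
  over any commutative ring with polynomial size and depth
  $O(\log^2n)$. The ring $R$ has polynomially many elements, so a
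  scalar can be inverted by exhaustive search. All other steps are
  matrix products and sums.
\end{proof}

Algorithm~\ref{algo:tu} makes one such evaluation. The algorithm of
Section~\ref{sec:violator} makes $O(n^2)$ of them, and $O(n)$
interpolations that cost $\Ot(n^2)$ each. The algorithm of
Section~\ref{sec:signing} makes polynomially many independent
evaluations and solves one linear system over $\F_2$, which is
possible in polylogarithmic parallel time~\cite{Mulmuley87}. This
completes the proof of Theorem~\ref{theo:algo}.

\end{document}
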